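# The Eyring–Kramers law for mean-field interacting diffusions and SPDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ reversible diffusions, or $N$ stochastic reaction–diffusion equations, with mean-field interaction at a fixed temperature. We assume that the free energy has nondegenerate critical points, possibly up to a compact symmetry group. We prove that the generator has one exponentially small eigenvalue for each local minimum, with a gap above them that is uniform in $N$. We compute these eigenvalues and the metastable transition times up to a factor $1+o(1)$. The prefactor involves Fredholm determinants and the unstable eigenvalue of the linearised McKean–Vlasov equation.

## 1. Introduction

Consider the system
$$dX_i=-\nabla V(X_i)\,dt-\frac1N\sum_{j=1}^N\nabla_1W(X_i,X_j)\,dt+\sqrt2\,dB_i,\qquad 1\le i\le N. \tag{1}$$
On bounded time intervals, its empirical measure $\mu_N$ follows the McKean–Vlasov equation. If that equation has several stable states, the approximation eventually fails. The limit stays in one basin forever, while the particle system moves between basins. We determine the times of these transitions.

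**Previous results.**

- Liu, Liu and Wang [LLW] study interacting SPDEs in order to understand the long-time effect of finite $N$. They obtain Gaussian fluctuations of a reduced equation on bounded time intervals.
- Dawson and Gärtner [DG] announced in 1986 that transitions take time $e^{N(\Delta+o(1))}$, where $\Delta$ is a free energy barrier. Gvalani and Schlichting [GS] bounded transition probabilities on the torus.
- Monmarché [M1] proved that, for quadratic interaction, exit times are exponentially long and asymptotically exponential in law.
- Banerjee [Ba] recently identified the sharp exponent for general interactions on the circle, modulo rotations.
- The most precise estimates are those of Bashiri and Menz [BM], for real-valued particles with quadratic interaction. At fixed temperature they determine the mean transition time up to a constant factor, starting from a last-exit distribution. They obtain the prefactor only in an additional zero-temperature limit, for strong coupling. They leave open both the formula at fixed temperature and the case of deterministic initial data.

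**What is new.** We solve both problems of [BM], for general interactions and any number of wells. The particles may live on a compact manifold, in $\mathbb R^d$, or in a function space. We also find all the small eigenvalues and treat continuous symmetries. For interacting SPDEs, even the exponent appears to be new. We do not treat nonreversible systems, such as those with the general coloured noise of [LLW]. Unlike [Ba], we need nondegeneracy.

Eyring–Kramers laws are known for small noise [BEGK, BG, BD] and for some mean-field spin systems [BBI]. In (1) the noise is not small, the dimension grows, and in general no finite set of order parameters evolves autonomously. Our proof has two main ingredients. Lemma 3 confines functions of bounded energy to within $N^{-1/2}$ of the stationary states. Section 5 builds a reaction coordinate from the adjoint linearised McKean–Vlasov equation.

Several ideas are borrowed. Lemma 3 adapts a device of Chatterjee [Ch]. Error-function test functions are used as in [BEGK, LM]. Feature maps and a smoothed free energy appear in [BBD, M2], and Lemma 2 is in the spirit of [Bo].

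## 2. Setting and results

### The model

Each particle lives in a space $E$, in one of three settings.

**(a)** $E$ is a closed connected Riemannian manifold. The potentials $V,W$ are smooth and $W$ is symmetric.

**(b)** $E=\mathbb R^d$. The potential $V\in C^2$ has Hessian bounded below, and is the sum of a strongly convex function and a bounded function.

**(c)** $E=L^2(0,\pi)$ and $-\nabla V(u)=\Delta u-P'(u)$, with Dirichlet boundary conditions. Here $P$ is a polynomial of even degree at least $4$ with positive leading coefficient, and the $B_i$ are cylindrical Wiener processes.

In (b) and (c) we assume
$$W(x,y)=\tfrac\gamma2|x-y|^2+\langle\phi_0(x),A_0\phi_0(y)\rangle,\qquad\gamma\ge0 .$$
Here $\phi_0$ is a $C^2$ map into a separable Hilbert space, bounded together with two derivatives, and $A_0$ is bounded and self-adjoint. For example, the second term can be any even Schwartz function of $x-y\in\mathbb R^d$.

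Let $\mathsf p\propto e^{-V}dx$ in (a) and (b), and $\mathsf p\propto e^{-\int P(u)}\mathcal N(0,(-\Delta)^{-1})$ in (c). The free energy on the Wasserstein space $(\mathcal P_2(E),\mathcal W_2)$ is
$$\mathcal F(\mu)=\operatorname{Ent}(\mu\,|\,\mathsf p)+\tfrac12\iint W\,d\mu\,d\mu .$$

### The landscape

A *stationary state* is a probability measure $z\propto e^{-\int W(\cdot,y)z(dy)}\mathsf p$. On the space $L^2_0(z)$ of mean-zero functions, define the Hessian $H_z$ by
$$\langle k,H_zk\rangle=\int k^2dz+\iint W(x,y)k(x)k(y)\,z(dx)z(dy).$$
The operator $H_z-I$ is trace class, and we put $D_z=\det H_z$. Let $L_z\le0$ be the generator of the form $\int|\nabla k|^2dz$. The McKean–Vlasov equation linearised at $z$ is $\partial_tk=L_zH_zk$. We assume the Morse condition

**(ND)** $D_z\ne0$ for every stationary state $z$.

Call $z$ *stable* if $H_z>0$, and a *saddle* if $H_z$ has exactly one negative eigenvalue, counted with multiplicity. We will see that there are finitely many stationary states. We will also see that at a saddle $s$ the operator $L_sH_s$ has exactly one positive eigenvalue $\lambda_s$. Let $\mathcal M$ be the set of stable states and $n=|\mathcal M|$.

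Let $e$ be a unit eigenvector for the negative eigenvalue of $H_s$, and let $s_{\pm\epsilon}\propto \exp(\pm\epsilon e)\,s$ for small $\epsilon>0$. Choose $s^\pm\in\mathcal M$ in the path component of $\{\mathcal F<\mathcal F(s)\}$ that contains $s_{\pm\epsilon}$. Such states exist by Lemma 7, and any choice is allowed. For $v\in\mathbb R^{\mathcal M}$ write $d_sv=v(s^+)-v(s^-)$, and put
$$w_z=|D_z|^{-1/2}e^{-N\mathcal F(z)},\qquad \mathsf c_s=\frac{\lambda_s}{2\pi}\,w_s,\qquad \mathcal K_N(v)=\sum_{s\text{ saddle}}\mathsf c_s\,(d_sv)^2 .$$
Let $\hat\sigma_1\le\dots\le\hat\sigma_n$ be the eigenvalues of $\mathcal K_N$ relative to $\|v\|_w^2=\sum_aw_av(a)^2$. These are the relaxation rates of an explicit Markov chain on $\mathcal M$. They are exponentially small because $\mathcal F(s^\pm)<\mathcal F(s)$.

### Results

Let $\mathcal L$ be the generator of (1), acting on $L^2$ of its Gibbs measure.

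**Theorem 1 (spectrum).** Assume (ND). There is $c>0$ such that, for large $N$, the spectrum of $-\mathcal L$ in $[0,c]$ consists of exactly $n$ eigenvalues $\sigma_1\le\dots\le\sigma_n$. Moreover,
$$\sigma_k=(1+o(1))\,\hat\sigma_k,\qquad 1\le k\le n .$$

**Theorem 2 (transition times).** Assume (ND). Let $a\in\mathcal M$. Let $\mathcal B\subset\mathcal M\setminus\{a\}$ be nonempty and contain every stable $b\ne a$ with $\mathcal F(b)\le\mathcal F(a)$. Put
$$T_N=\frac{w_a}{\min\{\mathcal K_N(v):v(a)=1,\ v|_{\mathcal B}=0\}} .$$
Start (1) from deterministic configurations whose empirical measures converge in $\mathcal W_2$ to $\mu_0$. Suppose that the McKean–Vlasov solution from $\mu_0$ converges to $a$. Fix a sufficiently small $r>0$, and let $\tau$ be the first time at which $\mathcal W_2(\mu_N,\mathcal B)\le r$.

Then $\tau/T_N$ converges in law to an exponential variable of mean one. If $\mathcal B=\mathcal M\setminus\{a\}$, all moments converge as well. In particular, for two stable states and one saddle $s$,
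$$\boxed{\ \mathbb E\,\tau=(1+o(1))\,\frac{2\pi}{\lambda_s}\sqrt{\frac{|D_s|}{D_a}}\ e^{N(\mathcal F(s)-\mathcal F(a))}.\ } \tag{2}$$

Translation-invariant models violate (ND) at every nonuniform stationary state. The next theorem allows this degeneracy.

**Theorem 3 (symmetry).** In setting (a), let a compact connected Lie group $\mathsf G$ act on $E$ by isometries preserving $V$ and $W$. Instead of (ND), assume that $\ker H_z$ is the tangent space of the orbit $\mathsf Gz$, for every stationary $z$. Let $k_z$ be the dimension of this orbit, and $\mathrm{vol}_z$ its volume in the invariant metric induced by $L^2_0(z)$. Let $D_z$ be the product of the nonzero eigenvalues of $H_z$, and put
$$w_z=(N/2\pi)^{k_z/2}\,\mathrm{vol}_z\,|D_z|^{-1/2}e^{-N\mathcal F(z)} .$$
Then Theorems 1 and 2 hold with states replaced by orbits, and with $\mathcal L$ restricted to $\mathsf G$-invariant functions.

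For instance, escape from the uniform state on $\mathbb T^d$ through a $d$-dimensional orbit of saddles takes time of order $N^{-d/2}e^{N\Delta}$.

We verify all the hypotheses for two basic models, in which a bar denotes the average over particles:
$$dX_i=\big[X_i-gX_i^3+\gamma(\bar X-X_i)\big]dt+\sqrt2\,dB_i,\qquad\gamma>0, \tag{DZ}$$
$$du_i=\big[\Delta u_i+\gamma u_i-gu_i^3+\gamma(\bar u-u_i)\big]dt+\sqrt2\,dB_i,\qquad1<\gamma<4. \tag{AC}$$
After rescaling, $g>0$ is the temperature. The first is the Desai–Zwanzig model studied in [BM]. The second is the equation of [LLW] with cubic nonlinearity, linear coupling and white noise. In both, let $\nu$ be the stationary state with mean zero. Let $C_m$ be the covariance operator of $\nu_m\propto e^{\gamma\langle m,\cdot\rangle}\nu$.

**Corollary.** The models (DZ) and (AC) have several stationary states exactly when $\gamma\|C_0\|>1$, which holds for small $g$. Throughout this regime there are two stable states $\nu_{\pm m_*}$ and one saddle $s=\nu$, and no other stationary states. Formula (2) holds with
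$$D_s=\det(I-\gamma C_0),\qquad D_a=\det(I-\gamma C_{m_*}),$$
and the spectral gap is $(2+o(1))/\mathbb E\tau$. For (DZ), the rate $\lambda_s$ is the positive root of
$$\gamma\,\big\langle x,(-L_s)(\lambda-L_s)^{-1}x\big\rangle_{L^2(s)}=1,$$
and $\lambda_s<\gamma-1/C_0$.

The fixed-temperature lower bound in [BM] has the form (2) with $\gamma-1/C_0$ in place of $\lambda_s$. Thus, for (DZ), reducing to the empirical mean gives the wrong prefactor at every temperature in this regime.

## 3. Preliminaries

Throughout, $N$ is large and the constants $c,C>0$ do not depend on $N$. The space $E^N$ carries the $\ell^2$ product metric.

### Standard facts

The drift of (1) is one-sided Lipschitz uniformly in $N$. On a manifold, the corresponding statement is a uniform lower bound on the Bakry–Émery curvature. We use the following standard consequences; see [BGL, Sz] and, for (c), [DP, DRW].

**(F1)** System (1) is a reversible diffusion. Its Dirichlet form is the closure of the gradient form on bounded Lipschitz functions.

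**(F2)** Its semigroup satisfies the Harnack inequality $(P_1u(x))^2\le e^{Cd(x,y)^2}P_1(u^2)(y)$. The one-particle semigroup $P^z_t=e^{tL_z}$ satisfies $\operatorname{Lip}(P_t^zk)\le C\operatorname{Lip}(k)$ for $t\le1$, and $|\nabla P^z_1k|^2\le CP^z_1(k^2)$.

**(F3)** If the initial empirical measures converge in $\mathcal W_2$, then $\mu_N$ converges in probability to the McKean–Vlasov solution, in $\mathcal W_2$ and uniformly on bounded time intervals. In (b) and (c) this is the usual synchronous coupling argument.

### Features

In (a), put $\mathbb H=H^{-j}(E)$ with $j$ large, $\phi(x)=\delta_x$ and $\nu=\mathsf p$. Define $A$ by $\langle\delta_x,A\delta_y\rangle=W(x,y)$. In (b) and (c), put
$$\phi(x)=(x,\phi_0(x)),\qquad A=(-\gamma I)\oplus A_0,\qquad\nu\propto e^{-\gamma|x|^2/2}\mathsf p .$$
In all cases $\phi$ is a Lipschitz map into a Hilbert space $\mathbb H$. Write $m_\mu=\mu(\phi)$ and $m_N=\mu_N(\phi)$.

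Adding a constant to $\mathcal F$ changes none of our statements. So we may take
$$\mathcal F(\mu)=\operatorname{Ent}(\mu|\nu)+\tfrac12\langle m_\mu,Am_\mu\rangle .$$
The unnormalised Gibbs measure and the Dirichlet form are
$$Q=e^{-\frac N2\langle m_N,Am_N\rangle}\nu^{\otimes N},\qquad\mathcal E(u)=\int|\nabla u|^2dQ .$$
Norms of functions and vector fields on $E^N$ are taken in $L^2(Q)$.

For a stationary state $z$, expanding the square gives the exact identity
$$Q=e^{-N\mathcal F(z)}\rho\ z^{\otimes N},\qquad\rho=e^{-\frac12\langle S,AS\rangle},\qquad S=\sqrt N(m_N-m_z). \tag{3}$$
When $z$ is understood, $\mathbf P$ and $\mathbf E$ refer to $z^{\otimes N}$. The map $J:L_0^2(z)\to\mathbb H$ given by $Jk=z(k\phi)$ is Hilbert–Schmidt, and $H_z=I+J^*AJ$.

### The self-consistency map

Let $M$ be the closed convex hull of $\phi(E)\cup\{0\}$. For $m\in M$ and $t\in[0,1]$ put
$$\nu_{m,t}\propto e^{-\langle Am,\phi\rangle-\frac t2\langle\phi,A\phi\rangle}\nu,\qquad\Psi_t(m)=\nu_{m,t}(\phi),\qquad\Psi=\Psi_0 .$$
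The map $z\mapsto m_z$ is a bijection from the stationary states onto the set $\mathcal C$ of fixed points of $\Psi$.

The measures $\nu_{m,t}$ satisfy a uniform log-Sobolev inequality, and
$$\int e^{c|\phi-\Psi_t(m)|^2}d\nu_{m,t}\le2. \tag{4}$$
In (a) this holds because their densities are bounded above and below. In (b) and (c), let $\alpha>0$ be the convexity constant of $V$, with $\alpha=1$ in (c). Up to a density bounded above and below, $\nu_{m,t}$ is $(\alpha+(1-t)\gamma)$-strongly log-concave. In (c), this comparison measure is also a log-concave perturbation of $\mathcal N(0,(-\Delta)^{-1})$. The Bakry–Émery and Holley–Stroock criteria give the log-Sobolev inequality. The Brascamp–Lieb inequality bounds $\int|\phi-\Psi_t(m)|^2d\nu_{m,t}$, and Herbst's argument then gives (4).

**Lemma 1.** The maps $\Psi_t$ are uniformly Lipschitz on $M$. For some $\vartheta<1$,
$$|\Psi_t(m)-\Psi(m)|\le Ct(1+|m|),\qquad|\Psi(m)|\le\vartheta|m|+C .$$
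Under (ND), the set $\mathcal C$ is finite and nonempty, and $|m-\Psi(m)|\ge c\operatorname{dist}(m,\mathcal C)$ on $M$.

*Proof.* The derivatives of $\Psi_t(m)$ in $m$ and $t$ are covariances. So (4) gives the Lipschitz bound and the first inequality.

The second inequality concerns only the unbounded component $x$ of $\phi$. At $t=0$, the mean of $x$ under the log-concave comparison measure is $\gamma/(\alpha+\gamma)$-Lipschitz in $m$, by Brascamp–Lieb. A bounded change of density moves this mean by a bounded amount.

For bounded $m$, the densities $d\nu_{m,0}/d\nu$ are bounded in $L^2(\nu)$. The map $k\mapsto\nu(k\phi)$ is compact, so $\Psi$ maps bounded sets to precompact sets. By Schauder's theorem, $\mathcal C\neq\emptyset$. Also, any sequence along which $|m-\Psi(m)|\to0$ has a subsequence converging to a point of $\mathcal C$.

At $m_z$ we have $I-D\Psi=I+JJ^*A$, which is invertible because $H_z$ is. So fixed points are isolated, and the lower bound holds near each of them. It holds for large $m$ because $\vartheta<1$, and elsewhere by the subsequence property. ∎

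### Large deviations and Laplace asymptotics

Let $\Lambda(h)=\log\nu(e^{\langle h,\phi\rangle})$, and put
$$f(m)=\Lambda^*(m)+\tfrac12\langle m,Am\rangle=\inf\{\mathcal F(\mu):m_\mu=m\}.$$
In (b) and (c), $\nu(e^{p\gamma|x|^2/2})<\infty$ for some $p>1$. By the entropy inequality and Jensen's inequality, this gives $f\ge c\Lambda^*-C$ and the moment condition of Varadhan's lemma. Both are trivial in (a). Cramér's theorem [DZ] therefore shows that $f$ has compact sublevel sets, and that
$$Q(m_N\in Z)\le e^{-N(\ell+c)}\quad\text{for each closed }Z\subset\mathbb H\text{ disjoint from }\{f\le\ell\}, \tag{5}$$
where $c>0$ depends on $Z$ and $\ell$.

Fix a stationary $z$ and a function $\psi\in L_0^2(z)$ with $z(e^{|\psi|})<\infty$, possibly zero. Put $Y=\sqrt N\mu_N(\psi)$. For a bounded quadratic form $q$ on $\mathbb H\oplus\mathbb R$, define $H^q$ by
$$\langle k,H^qk\rangle=\|k\|^2+q(Jk,\langle\psi,k\rangle).$$
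Under $\mathbf P$, the pair $(S,Y)$ has a Gaussian limit. Under this limit, $e^{-q/2}$ has mean $(\det H^q)^{-1/2}$ if $H^q>0$. The mean is infinite if $H^q$ has a negative eigenvalue.

**Lemma 2.** If $H^q>0$, there are $\delta_0>0$ and $p>1$ such that
$$\min\big(\rho,e^{-q(S,Y)/2}\big)\,1_{\{|m_N-m_z|\le\delta_0\}}$$
is bounded in $L^p(\mathbf P)$. For each $\delta'>0$, its integral over $\{|m_N-m_z|\ge\delta'\}$ is exponentially small.

*Proof.* We use Bernstein's inequality in Hilbert space [PS]. For i.i.d. centred $\zeta_i$ with an exponential moment and $\mathbf E|\zeta_1|^2<\sigma^2$, it gives
$$\mathbf P\Big(\Big|N^{-1/2}\sum\zeta_i\Big|\ge t\Big)\le2\exp\Big(-\frac{t^2}{2\sigma^2+Ct/\sqrt N}\Big). \tag{6}$$
Put $\hat S=(S,Y)$. The event $\{|\hat S|>\epsilon\sqrt N\}$ has probability at most $2e^{-c(\epsilon)N}$, whereas $\rho\le e^{\|A\|\delta_0^2N}$ on the set considered. We choose $\delta_0$ last. It is then enough to bound $e^{-q(\hat S)/2}$ in $L^p$ on $\{|\hat S|\le\epsilon\sqrt N\}$, for some $\epsilon>0$.

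Choose $\eta\in(0,\frac14)$ with $H^q\ge4\eta$. Let $\Gamma$ be the covariance of $\hat S$, and let $\Pi$ project onto finitely many eigenvectors of $\Gamma$ with positive eigenvalues. On the range of $\Pi$ put $|y|_\Gamma^2=\langle y,\Gamma^{-1}y\rangle$. There we have $-q(y)\le(1-4\eta)|y|^2_\Gamma$. Hence
$$-q(\hat S)\le(1-3\eta)|\Pi\hat S|_\Gamma^2+C_1|\Pi^\perp\hat S|^2,$$
with $C_1$ independent of $\Pi$.

Take $p>1$ with $p^2(1-3\eta)\le1-2\eta$, and let $p'$ be its conjugate exponent. By Hölder's inequality it suffices to bound, on our event, the expectations of
$$e^{(1-2\eta)|\Pi\hat S|_\Gamma^2/2}\qquad\text{and}\qquad e^{pp'C_1|\Pi^\perp\hat S|^2/2}.$$
For the second, choose $\Pi$ so that $\operatorname{tr}(\Pi^\perp\Gamma)$ is small, and use (6) with $\epsilon$ small. For the first, apply (6) in the directions of a fine finite net of the unit sphere. For $t/\sqrt N$ small, this gives $\mathbf P(|\Pi\hat S|_\Gamma\ge t)\le Ce^{-(1-\eta)t^2/2}$, which suffices.

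The last assertion follows from (6) and Hölder's inequality. ∎

Fix $\delta>0$ small enough for the finitely many local statements below. In particular, the $3\delta$-balls about the points $m_z$ are disjoint. Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
$$\chi_z=\chi(|m_N-m_z|/\delta),\qquad\Omega_a=\{\mathcal W_2(\mu_N,a)\le r\}\quad(a\in\mathcal M).$$
We call $\Omega_a$ a *well*. Take $r$ so small that $|m_N-m_a|<\delta/2$ on $\Omega_a$. By (3), Lemma 2 and the law of large numbers,
$$Q(\Omega_a)\sim Q(|m_N-m_a|\le2\delta)\sim w_a,\qquad Q(\delta/2\le|m_N-m_a|\le2\delta)\le e^{-cN}w_a. \tag{7}$$

## 4. A gap that is uniform in $N$

**Lemma 3.** For every $u$ in the domain of $\mathcal E$,
$$N\int\operatorname{dist}(m_N,\mathcal C)^2\,u^2\,dQ\le C\big(\|u\|^2+\mathcal E(u)\big).$$

*Proof.* We may assume that $u$ is bounded and Lipschitz. Put $m^i=m_N-\phi(x_i)/N$. Under $Q$, the conditional law of $x_i$ given the other coordinates is $\nu_{m^i,1/N}$. Write $E_i$ for this conditional expectation, and put $\xi_i=\phi(x_i)-\Psi_{1/N}(m^i)$. Then $E_i\xi_i=0$. The entropy inequality, (4) and the log-Sobolev inequality give
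$$E_i[u^2|\xi_i|^2]\le CE_i[u^2+|\nabla_iu|^2],\qquad|E_i[u^2\xi_i]|^2\le C\,E_i[u^2]\,E_i|\nabla_iu|^2. \tag{8}$$
In particular, $\mathcal X:=N^{-1}\sum_i\int u^2|\xi_i|^2dQ\le C(\|u\|^2+\mathcal E(u))$.

Let
$$R=\frac1N\sum_i\xi_i=m_N-\frac1N\sum_j\Psi_{1/N}(m^j).$$
As a function of $\phi(x_i)\in M$, this is $C/N$-Lipschitz. Let $R_i$ be its value when $\phi(x_i)$ is replaced by $\Psi_{1/N}(m^i)$. Then $R_i$ does not depend on $x_i$, and $|R-R_i|\le C|\xi_i|/N$.

Put $\mathcal Y=N\int|R|^2u^2dQ$. By (8) and the Cauchy–Schwarz inequality,
$$\begin{aligned}\mathcal Y&=\sum_i\int\langle E_i[u^2\xi_i],R_i\rangle\,dQ+\sum_i\int u^2\langle\xi_i,R-R_i\rangle\,dQ\\&\le C\Big(\sum_i\int|R_i|^2u^2dQ\Big)^{1/2}\mathcal E(u)^{1/2}+C\mathcal X\\&\le C(\mathcal Y+\mathcal X)^{1/2}\mathcal E(u)^{1/2}+C\mathcal X .\end{aligned}$$
Hence $\mathcal Y\le C(\|u\|^2+\mathcal E(u))$.

By Lemma 1, $|\phi(x_i)|\le C(1+|m_N|+|\xi_i|)$ for large $N$. Using Lemma 1 again,
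$$c\operatorname{dist}(m_N,\mathcal C)\le|m_N-\Psi(m_N)|\le|R|+\frac CN\Big(1+\operatorname{dist}(m_N,\mathcal C)+\frac1N\sum_i|\xi_i|\Big).$$
Absorb the distance on the right, square, and integrate against $Nu^2Q$. ∎

**Proposition 4.** If $\int_{\Omega_a}u\,dQ=0$ for every $a\in\mathcal M$, then $\|u\|^2\le C\mathcal E(u)$.

*Proof.* Suppose not. Then along a subsequence there are such functions $u=u_N$ with $\|u\|=1$ and $\mathcal E(u)\to0$. Fix a stationary $z$ and put $\tilde u=e^{-N\mathcal F(z)/2}u$. By (3),
$$\mathbf E[\rho\tilde u^2]=1,\qquad\mathbf E[\rho|\nabla\tilde u|^2]\to0 .$$
For $K\ge1$ let $\zeta_K=\chi(|S|/K)$. Then $|\nabla\zeta_K|\le C/K$ and $\mathbf P(\zeta_K\ne1)\le C/K^2$. On the support of $\zeta_K$, the density $\rho$ lies between two positive constants depending only on $K$.

The product measure $z^{\otimes N}$ satisfies Poincaré and log-Sobolev inequalities uniformly in $N$. Applying the former to $\zeta_K\arctan\tilde u$ gives
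$$\limsup_N\operatorname{Var}(\arctan\tilde u)\le C/K^2\quad\text{for every }K.$$
So, along a further subsequence, $\tilde u$ converges in probability to a constant $b\in[-\infty,\infty]$.

We claim that $b=0$. If $Z$ is the Gaussian limit of $S$, Fatou's lemma gives $b^2\,\mathbf Ee^{-\langle Z,AZ\rangle/2}\le1$. Thus $b$ is finite. If $z$ is not stable, the expectation is infinite, so $b=0$. If $z=a$ is stable, then $\rho\tilde u1_{\Omega_a}$ is uniformly integrable, by Lemma 2 and Cauchy–Schwarz. Therefore $0=\mathbf E[\rho\tilde u1_{\Omega_a}]\to bD_a^{-1/2}$, and again $b=0$.

By the log-Sobolev inequality, $(\zeta_K\tilde u)^2$ has bounded entropy, so it is uniformly integrable. It follows that $\int_{\{|S|\le K\}}u^2dQ\to0$. Sum over the finitely many $z$, and apply Lemma 3 on the remaining set. We get $1\le C/K^2$ for every $K$, a contradiction. ∎

## 5. The reaction coordinate at a saddle

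Fix a saddle $s$, and write $H=H_s$, $L=L_s$ and $He=-\varkappa e$. Since $e=-(1+\varkappa)^{-1}J^*AJe$, we have $e=J^*l$ for some $l=l_s\in\mathbb H$.

**Lemma 5.** There is exactly one $\lambda>0$ for which
$$HL\psi=\lambda\psi \tag{9}$$
has a nonzero solution, and the solution is unique up to a scalar. It satisfies $s(e^{|\psi|})<\infty$, and $|\nabla\psi|\in L^p(s)$ for all $p<\infty$. Normalise it so that $s(|\nabla\psi|^2)=\lambda$ and $\beta:=\langle e,\psi\rangle/\varkappa\ge0$. Then $\beta>0$, the operators
$$H_1=H+2\psi\otimes\psi,\qquad H_2=H+\beta^{-1}(e\otimes\psi+\psi\otimes e)$$
are positive definite, and $\det H_1=|D_s|$.

The substitution $h=L\psi$ turns (9) into $LHh=\lambda h$. So $\lambda=\lambda_s$.

*Proof.* Put $R_\lambda=(I+\lambda(-L)^{-1})^{-1/2}$. The compact operator $R_\lambda(H-I)R_\lambda$ is norm-continuous in $\lambda$ and tends to $0$ as $\lambda\to\infty$. At $\lambda=0$ its lowest eigenvalue is below $-1$. Hence it has the eigenvalue $-1$ for some $\lambda>0$. This gives $h\neq0$ with $Hh=\lambda L^{-1}h$, which is (9) for $\psi=L^{-1}h$.

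For two solutions with positive eigenvalues,
$$\langle L\psi_1,HL\psi_2\rangle=-\lambda_2\,s(\nabla\psi_1\cdot\nabla\psi_2).$$
By symmetry this vanishes if $\lambda_1\ne\lambda_2$. So $H$ is negative definite on the span of all such $L\psi$, and this span has dimension one.

The function $b=(H-I)L\psi$ lies in the range of $J^*$, so it is Lipschitz. Also $\psi=(\lambda-L)^{-1}b$. Jensen's inequality gives $s(e^{|\psi|})\le s(e^{|b|/\lambda})<\infty$. Next,
$$\psi=\int_0^1e^{-\lambda t}P^s_tb\,dt+e^{-\lambda}P^s_1\psi .$$
By (F2), $|\nabla\psi|^2\le C+CP^s_1(\psi^2)$, which has all moments.

Finally, $\langle\psi,H^{-1}\psi\rangle=\langle\psi,L\psi\rangle/\lambda=-1$. Since $H^{-1}>0$ on $e^\perp$, this forces $\beta\ne0$. We also have $\langle e,H^{-1}\psi\rangle=-\beta$ and $\langle e,H^{-1}e\rangle=-1/\varkappa$. The determinant formula for finite-rank perturbations gives
$$\det H_1=-D_s>0,\qquad\det H_2=-D_s/(\varkappa\beta^2)>0 .$$
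Both operators are positive on $e^\perp$, so each has at most one nonpositive eigenvalue. The sign of the determinant excludes it. ∎

Let $\Phi$ be the standard normal distribution function, and put
$$Y=\sqrt N\mu_N(\psi),\qquad Y'=\langle l,S\rangle,\qquad\theta_s=\Phi(Y),\qquad\Xi_s=\chi_s\nabla\theta_s .$$

**Lemma 6.**

1. $\|\Xi_s\|^2\sim\mathsf c_s$.
2. $|\int\Xi_s\cdot\nabla u\,dQ|\le CN^{-1/2}\mathsf c_s^{1/2}\|u\|$ for every $u$ in the domain of $\mathcal E$.
3. $\int_{\{\delta\le|m_N-m_s|\le2\delta\}}(\theta_s-1_{\{Y'>0\}})^2dQ\le e^{-cN}\mathsf c_s$.

*Proof.* Lemma 2 applies to the weights $\rho e^{-Y^2}$ and $\rho\min(1,e^{-YY'/\beta})$, which correspond to $H_1$ and $H_2$. Since $|\nabla Y|^2=\mu_N(|\nabla\psi|^2)$,
$$e^{N\mathcal F(s)}\|\Xi_s\|^2=\frac1{2\pi}\mathbf E\big[\chi_s^2\rho e^{-Y^2}\mu_N(|\nabla\psi|^2)\big]\longrightarrow\frac{\lambda}{2\pi}(\det H_1)^{-1/2}.$$
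This is (1). Statement (3) follows from Lemma 2 and the bound
$$(\Phi(Y)-1_{\{Y'>0\}})^2\le e^{-Y^2}+1_{\{YY'\le0\}}\le e^{-Y^2}+\min(1,e^{-YY'/\beta}).$$

For statement (2), the identity $Q\propto\rho\,s^{\otimes N}$ shows that $\mathcal L=\sum_iL^{(i)}+\nabla\log\rho\cdot\nabla$. Therefore
$$\mathcal LY=\sqrt N\mu_N(L\psi)-\langle AS,\mu_N(D\phi\,\nabla\psi)\rangle .$$
Integration by parts gives $s(D\phi\,\nabla\psi)=-JL\psi$. Moreover, $\langle AS,JL\psi\rangle=\sqrt N\mu_N((H-I)L\psi)$. So (9) yields
$$\mathcal LY=\lambda Y-\langle AS,(\mu_N-s)(D\phi\,\nabla\psi)\rangle .$$
Since $\Phi''(y)=-y\Phi'(y)$ and $s(|\nabla\psi|^2)=\lambda$, the leading terms of $\mathcal L\theta_s$ cancel:
$$\mathcal L\theta_s=-\Phi'(Y)\Big[\langle AS,(\mu_N-s)(D\phi\,\nabla\psi)\rangle+Y\,(\mu_N-s)(|\nabla\psi|^2)\Big]. \tag{10}$$
The bracket is $O(N^{-1/2})$ in every $L^p(\mathbf P)$, $p<\infty$. So is $\nabla\chi_s\cdot\nabla Y$, because $|\nabla\chi_s|\le CN^{-1/2}$. Lemma 2 and Hölder's inequality give
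$$\|\chi_s\mathcal L\theta_s+\nabla\chi_s\cdot\nabla\theta_s\|^2\le C\mathsf c_s/N .$$
Integration by parts now proves statement (2). It is legitimate because $\theta_s$ lies in the domain of $\sum_iL^{(i)}$, and $\rho\chi_s$ is bounded and Lipschitz for each $N$. ∎

## 6. Global test functions and the spectrum

**Lemma 7.** The states $s^\pm$ exist, and the graph on $\mathcal M$ with edges $\{s^-,s^+\}$ is nonempty and connected. Suppose that $d_sv=0$ for every saddle with $\mathcal F(s)<\ell$. Let $\Sigma_\ell$ be the set of saddles with $\mathcal F(s)=\ell$. Then there is a locally constant function $\hat v$ on
$$\{f\le\ell\}\setminus\{m_s:s\in\Sigma_\ell\}$$
with the following properties.

- $\hat v(m_a)=v(a)$ for every stable $a$ with $\mathcal F(a)\le\ell$.
- Near $m_s$, for $s\in\Sigma_\ell$, the domain avoids the hyperplane $\langle l_s,m-m_s\rangle=0$. On the side where $\pm\langle l_s,m-m_s\rangle>0$, we have $\hat v=v(s^\pm)$.

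*Proof.* The function $f$ need not be smooth, so we use its Moreau envelope. For a large $\kappa>\|A\|$, put
$$F(m)=\min_y\big\{f(y)+\tfrac\kappa2|m-y|^2\big\}\le f(m).$$

*Regularity.* The minimised function is strongly convex. Its minimiser $\hat m$ is characterised by
$$\hat m=\nabla\Lambda(h),\qquad h=\kappa m-(A+\kappa)\hat m .$$
Since $\Lambda''\ge0$ and $A+\kappa>0$, the implicit function theorem shows that $\hat m$ is smooth in $m$. Also $\nabla F=\kappa(m-\hat m)$. So the critical points of $F$ are the $m_z$, and $F(m_z)=\mathcal F(z)$.

We have $f(\hat m)\le F(m)$, and $f$ has compact sublevel sets. Hence $F$ is bounded below and satisfies the Palais–Smale condition.

*Hessians.* Differentiating the equation for $\hat m$ gives
$$\langle y,F''(m_z)y\rangle=\min_{k\in L^2_0(z)}\big\{\langle k,H_zk\rangle+\kappa|y-Jk|^2\big\}. \tag{11}$$
The form in braces is congruent both to $H_z\oplus\kappa I$ and to $F''(m_z)\oplus(H_z+\kappa J^*J)$. The last summand is at least $I$. So $F''(m_z)$ is nondegenerate and has the same index as $H_z$.

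At a saddle, $\langle l,y\rangle=0$ implies $|y-Jk|\ge|\langle e,k\rangle|/|l|$. For large $\kappa$, the form (11) is therefore positive definite on $l^\perp$. By the Morse lemma, $\{F\le\mathcal F(s)\}\setminus\{m_s\}$ has two local components at $m_s$. They avoid the hyperplane, and they contain the points $m_{s_{\pm\epsilon}}=m_s\pm\epsilon Je+o(\epsilon)$. These points lie on opposite sides because $\langle l,Je\rangle=1$.

*Comparison with $\mathcal F$.* Two measures in $\{\mathcal F<\ell\}$ can be joined by a path in that set if and only if their means can be joined in $\{F<\ell\}$. One direction follows from $F(m_\mu)\le\mathcal F(\mu)$.

For the other, lift $m$ continuously to $\hat\mu(m)\propto e^{\langle h,\phi\rangle}\nu$. This measure satisfies $\mathcal F(\hat\mu(m))=f(\hat m)\le F(m)$. It remains to join $\mu$ to $\hat\mu(m_\mu)$. The functional $\mu'\mapsto\mathcal F(\mu')+\frac\kappa2|m_{\mu'}-m_\mu|^2$ is convex under mixtures and is minimised at $\hat\mu(m_\mu)$. So $\mathcal F\le\mathcal F(\mu)$ on the segment between the two measures.

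*Conclusion.* By Morse theory in Hilbert space [Pa], the sublevel sets of $F$ are built by attaching one cell for each critical point, of dimension equal to its index. Only cells of dimension $0$ or $1$ change the components. Thus every component of $\{F<\ell\}$ contains some $m_a$, so the states $s^\pm$ exist. Two points $m_a,m_b$ lie in the same component exactly when $a$ and $b$ are connected by edges of level below $\ell$. Taking $\ell$ large shows that the graph is connected.

Hence $v$ defines a locally constant function $\hat v$ on $\{F<\ell\}$. This set is locally connected at the regular points of level $\ell$, and at the critical points of that level with index at least $2$. So $\hat v$ extends to those points. A minimum $m_a$ of level $\ell$ is isolated in $\{F\le\ell\}$, and we put $\hat v(m_a)=v(a)$. Finally, restrict $\hat v$ to $\{f\le\ell\}$. ∎

**Proposition 8.** For small $r$ there is a linear map $\mathcal I$ from $\mathbb R^{\mathcal M}$ to the domain of $\mathcal E$ such that $\mathcal Iv=v(a)$ near each $\Omega_a$, and
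$$\Big\|\nabla\mathcal Iv-\sum_sd_sv\ \Xi_s\Big\|^2\le e^{-cN}\mathcal K_N(v)\quad\text{for all }v. \tag{12}$$

*Proof.* Let $\ell_1<\dots<\ell_p$ be the levels of the saddles, and put $\ell_{p+1}=\infty$. Let $\mathcal V_j$ be the space of $v$ with $d_sv=0$ whenever $\mathcal F(s)<\ell_j$. Then $\mathcal V_1=\mathbb R^{\mathcal M}$, and $\mathcal V_{p+1}$ consists of the constants. Choose complements $\mathcal V_j=\mathcal U_j\oplus\mathcal V_{j+1}$, and a basis of each $\mathcal U_j$. Put $\mathcal I1=1$.

Let $v$ be a basis vector of $\mathcal U_j$, and let $\ell=\ell_j$. Remove from $\{f\le\ell\}$ the open $\delta$-balls about the points $m_s$, $s\in\Sigma_\ell$. The remaining set is compact. On it, $\hat v$ takes finitely many values, on disjoint compact pieces.

There is therefore a bounded Lipschitz function $U$ on $\mathbb H$, independent of $N$, which extends $\hat v$ and is locally constant on an open neighbourhood $O$ of this set. We may also require $U=v(a)$ near every $m_a$, including those above level $\ell$. After shrinking $O$,
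$$U(m)=v(s^-)+d_sv\,1_{\{\langle l_s,m-m_s\rangle>0\}}\quad\text{on }O\cap\{\delta\le|m-m_s|\le2\delta\}.$$
Define
$$\mathcal Iv=U(m_N)+\sum_{s\in\Sigma_\ell}\chi_s\big[v(s^-)+d_sv\,\theta_s-U(m_N)\big].$$
For small $r$ this equals $v(a)$ near $\Omega_a$. The difference $\nabla\mathcal Iv-\sum_{s\in\Sigma_\ell}d_sv\,\Xi_s$ equals
$$\Big(1-\sum_{s\in\Sigma_\ell}\chi_s\Big)\nabla[U(m_N)]+\sum_{s\in\Sigma_\ell}\nabla\chi_s\,\big[v(s^-)+d_sv\,\theta_s-U(m_N)\big].$$
This field is bounded, and it vanishes when $m_N$ lies in one of the $\delta$-balls. When $m_N\in O$, it is controlled by Lemma 6(3). On the remaining closed set, it is controlled by (5). Its squared norm is therefore at most $e^{-N(\ell+c)}$.

Lower saddles have $d_sv=0$. Higher saddles have $\|\Xi_s\|^2\le e^{-N(\ell+c)}$. So the left side of (12) is at most $e^{-N(\ell_j+c)}$ for this basis vector.

Extend $\mathcal I$ linearly. For general $v$, let $v_j$ be its component in $\mathcal U_j$. The map $v\mapsto v_j$ vanishes on $\mathcal V_{j+1}$, so
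$$|v_j|^2\le C\sum_{\mathcal F(s)\le\ell_j}(d_sv)^2 .$$
Hence $e^{-N\ell_j}|v_j|^2\le C\mathcal K_N(v)$, and (12) follows. ∎

**Proposition 9.** Let $u$ be in the domain of $\mathcal E$, and let $v(a)$ be the $Q$-average of $u$ over $\Omega_a$. Uniformly in $u$,
$$\mathcal E(\mathcal Iv)=(1+o(1))\mathcal K_N(v),\qquad\mathcal E(u)\ge(1-o(1))\mathcal K_N(v), \tag{13}$$
$$(1-o(1))\|v\|_w\le\|u\|\le(1+o(1))\|v\|_w+C\mathcal E(u)^{1/2}. \tag{14}$$

*Proof.* The fields $\Xi_s$ have disjoint supports. So the first statement follows from (12) and Lemma 6(1).

The function $u'=u-\mathcal Iv$ has average zero on every well. By (12), Lemma 6(2) and Proposition 4,
$$|\mathcal E(\mathcal Iv,u')|\le CN^{-1/2}\mathcal K_N(v)^{1/2}\mathcal E(u')^{1/2}.$$
Expanding $\mathcal E(\mathcal Iv+u')$ proves the second statement.

The lower bound in (14) follows from (7). For the upper bound put $u_0=\sum_av(a)\chi_a$. By (7), $\|u_0\|\sim\|v\|_w$ and $\mathcal E(u_0)=o(\|v\|_w^2)$. Now apply Proposition 4 to $u-u_0$. ∎

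**Proof of Theorem 1.** Let $\sigma_k$ be the min–max values of $\mathcal E$. Proposition 4 gives $\sigma_{n+1}\ge c$. The test functions $\mathcal Iv$ give $\sigma_k\le(1+o(1))\hat\sigma_k$ for $k\le n$. So the first $n$ values are eigenvalues, and they tend to zero.

On the span of the first $k\le n$ eigenfunctions we have $\mathcal E(u)=o(\|u\|^2)$. By (14), $\|u\|\sim\|v\|_w$ there, and in particular $u\mapsto v$ is injective. By (13), $\mathcal K_N(v)\le(1+o(1))\sigma_k\|v\|_w^2$ on a space of dimension $k$. Hence $\hat\sigma_k\le(1+o(1))\sigma_k$. ∎

## 7. Proof of Theorem 2

For $\mathcal A\subset\mathcal M$, let $\mathcal L^{\mathcal A}$ be the generator killed on the wells indexed by $\mathcal A$. Functions in its form domain vanish on those wells. Conversely, $\mathcal Iv$ belongs to this domain whenever $v|_{\mathcal A}=0$. The proof of Theorem 1 therefore gives two facts.

- $-\mathcal L^{\mathcal M}\ge c$.
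- The spectrum of $-\mathcal L^{\mathcal M\setminus\{a\}}$ below $c$ is one simple eigenvalue $\sigma^a\sim\mathcal K_N(1_a)/w_a\le e^{-cN}$.

Note also that $T_N\ge w_a/\mathcal K_N(1_a)\ge e^{cN}$.

Let $\mathbb P_Q$ be the stationary path measure with marginal $Q$. The standard capacity bound [FOT] says that the $\mathbb P_Q$-mass of paths meeting a closed set during $[0,1]$ is at most $C(\|u\|^2+\mathcal E(u))$, for any $u\ge1$ near that set. Take for $u$ a cutoff supported in the annulus of (7). For each $b\in\mathcal M$ we obtain
$$\mathbb P_Q\big(|m_N-m_b|=\delta\text{ at some time in }[0,2N^2]\big)\le e^{-cN}w_b. \tag{15}$$

**Step 1: starting from local equilibrium.** Let $\mathbb P^a$ be the law of the process started from $Q(\cdot\,|\,\Omega_a)$. Put $p(t)=\mathbb P^a(\tau>t,\ X_t\in\Omega_a)$. By the spectral theorem, $p$ is decreasing. For $\beta>0$,
$$Q(\Omega_a)\int_0^\infty e^{-\beta t}p(tT_N)\,dt=\sup_u\Big\{2\int_{\Omega_a}u\,dQ-\beta\|u\|^2-T_N\mathcal E(u)\Big\},$$
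where $u$ ranges over the form domain of $\mathcal L^{\mathcal B}$.

If $u$ has average $y$ on $\Omega_a$, then $\|u\|^2\ge y^2Q(\Omega_a)$. By (13), also $T_N\mathcal E(u)\ge(1-o(1))y^2w_a$. So the supremum is at most $(1+o(1))w_a/(1+\beta)$.

For the reverse bound, let $h$ be the minimiser in the definition of $T_N$. Then $0\le h\le1$, and our assumption on $\mathcal B$ gives $\|h\|_w^2\sim w_a$. By (13) and (14), the choice $u=\mathcal Ih/(1+\beta)$ attains the bound asymptotically. The continuity theorem for Laplace transforms now gives $p(tT_N)\to e^{-t}$ for $t>0$.

By stationarity,
$$\mathbb P^a(\tau>t+N^2,\ X_t\notin\Omega_a)\le Q(\Omega_a)^{-1}\,\mathbb P_Q(X_0\notin\Omega_a,\ \tau>N^2).$$
We claim that the right side tends to zero. Paths avoiding all wells during $[0,N^2]$ have mass at most $e^{CN-cN^2}$, because $-\mathcal L^{\mathcal M}\ge c$. Every other path in the event visits some $\Omega_b$ with $b\notin\mathcal B$. Such a path either starts in $\{|m_N-m_b|<\delta\}\setminus\Omega_a$ or belongs to the event in (15). Both possibilities have mass $o(w_a)$, by (7) and the assumption on $\mathcal B$.

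Thus $\mathbb P^a(\tau>t+N^2)-o(1)\le p(t)\le\mathbb P^a(\tau>t)$. Since $N^2=o(T_N)$, the ratio $\tau/T_N$ has the claimed limit under $\mathbb P^a$.

**Step 2: no early transition.** Let $\mathbb P$ be the law started from the given configuration. Let $\tau'\le\tau$ be the hitting time of the wells other than $\Omega_a$. The closure of the McKean–Vlasov trajectory is compact and contains no other stable state. Take $r$ smaller than its distance to those states.

Put $G(x)=\mathbb P_x(\tau'\le N^2)$, which is symmetric in the particles. For $\epsilon\le r$, let $\Omega^\epsilon=\{\mathcal W_2(\mu_N,a)\le\epsilon\}$. Any two points $x,y\in\Omega^\epsilon$ satisfy $d(x,y)^2\le4\epsilon^2N$ after a permutation of coordinates. So (F2) gives
$$(P_1G(x))^2\le e^{4C\epsilon^2N}P_1G(y).$$
Average over $y\in\Omega^\epsilon$ with respect to $Q$. By (15) and $Q(\Omega^\epsilon)\sim w_a$, the result is at most $2e^{4C\epsilon^2N-cN}$, with $c$ independent of $\epsilon$. Fix $\epsilon$ so that this tends to zero.

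By (F3) there is a time $t_1$ such that, with probability tending to one, $X_{t_1}\in\Omega^\epsilon$ and $\tau'>t_1+1$. The Markov property gives $\mathbb P(\tau'>N^2)\to1$. By (15), the same holds under $\mathbb P^a$.

**Step 3: loss of memory.** The initial configuration $x$ satisfies $d(x,y)^2\le CN$ for all $y\in\Omega_a$. Averaging (F2) over $\Omega_a$ gives $|P_1u(x)|\le e^{CN}\|u\|$. So the law of $X_1$ has a $Q$-density of norm at most $e^{CN}$.

Let $\varpi$ be the probability measure whose $Q$-density is proportional to the ground state of $\mathcal L^{\mathcal M\setminus\{a\}}$. For $t\ge1$, the spectral theorem gives
$$\mathbb P(X_t\in\cdot\,,\ \tau'>t)=\alpha_Ne^{-\sigma^at}\varpi+O(e^{CN-ct}) \tag{16}$$
in total variation, for some constant $\alpha_N$. Taking $t=N^2$ and using Step 2 shows that $\alpha_N\to1$.

The same argument applies to $\mathbb P^a$. Under both laws, therefore, $\tau>N^2$ with high probability, and the law of $X_{N^2}$ is within $o(1)$ of $\varpi$. So $\tau/T_N$ has the same limit under both.

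If $\mathcal B=\mathcal M\setminus\{a\}$, then $\tau=\tau'$ and $\sigma^aT_N\to1$. Integrating the total mass in (16) against $t^{k-1}dt$ over $t\ge N^2$ proves convergence of the $k$th moment. ∎

## 8. Proof of Theorem 3

Here $m_N=\mu_N\in\mathbb H=H^{-j}(E)$. The group acts orthogonally on $\mathbb H$ and commutes with $A$. Stationary states are smooth, so their orbits are compact submanifolds of $\mathbb H$. We use only invariant functions, and replace distances to states by distances to orbits. The preceding proofs need five changes.

**1. Localisation.** At $z$, the operator $I-D\Psi$ is Fredholm, and its kernel $J\ker H_z$ is the tangent space of the orbit. So it is bounded below on the normal space. The proof of Lemma 1 then shows that there are finitely many orbits, and that $|m-\Psi(m)|\ge c\operatorname{dist}(m,\mathcal C)$. Lemma 3 follows unchanged.

**2. Laplace asymptotics.** Fix $z$, with orbit $\mathcal O$ of dimension $k$. Let $e_1,\dots,e_k$ be an orthonormal basis of $\ker H_z$, and let $\Pi_0$ be the projection onto this kernel. The $e_i$ are smooth. For $\delta\ll\delta_1\ll1$ put
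$$\omega(m)=\exp\Big(-\frac N2\sum_i\big((m-z)(e_i)\big)^2\Big)1_{\{|m-z|<\delta_1\}},\qquad\bar\omega(m)=\int_{\mathsf G}\omega(g^{-1}m)\,dg .$$

Let $m$ lie in the $2\delta$-tube about $\mathcal O$. Then $\bar\omega(m)$ is $\mathrm{vol}_z^{-1}$ times the integral of $e^{-N|\xi(y)|^2/2}$ over the points $y=gz$ within $\delta_1$ of $m$. Here $\xi(y)=((m-y)(e_i\circ g^{-1}))_i$, for a smooth local choice of $g$.

The differential of $\xi$ is an isometry up to an error $O(|m-y|)$. So $\xi$ is a coordinate system, and it vanishes at a point within $O(\operatorname{dist}(m,\mathcal O))$ of $m$. Changing variables gives, uniformly on the tube,
$$\bar\omega(m)=(2\pi/N)^{k/2}\,\mathrm{vol}_z^{-1}\big(1+O(\operatorname{dist}(m,\mathcal O))+o(1)\big).$$
If $u$ is invariant and supported in the tube, then $\int u\,dQ=\int u\,(\omega/\bar\omega)(m_N)\,dQ$. Thus
$$\int u\,dQ=(N/2\pi)^{k/2}\,\mathrm{vol}_z\,e^{-N\mathcal F(z)}\,\mathbf E[u\,\rho\,\omega\,b_N], \tag{17}$$
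where $b_N$ is bounded and tends to $1$ in probability.

In Lemma 2, the weight $\rho\omega$ corresponds to the invertible operator $H_z+\Pi_0$, whose determinant is $D_z$. So (7) holds with the new weights.

**3. The gap.** For invariant $u\ge0$, averaging over $\mathsf G$ gives
$$\int_{\{\sqrt N\operatorname{dist}(m_N,\mathcal O)\le K\}}u\,dQ\ \le\ C_KN^{k/2}\int_{\{|S|\le2K\}}u\,dQ\ \le\ C_K'\int u\,dQ .$$
Repeat the proof of Proposition 4 with $\tilde u=N^{k/4}e^{-N\mathcal F(z)/2}u$. The second inequality supplies the local bounds on $\tilde u$ and $\nabla\tilde u$. Formula (17) replaces (3) in the proof that $b=0$. The first inequality transfers the conclusion to the whole orbit.

**4. Saddles.** The existence and uniqueness parts of Lemma 5 did not use invertibility of $H$. The solution $\psi$ is smooth. It lies in the range of $H$, so $\Pi_0\psi=0$. It follows that $\langle\psi,(H+\Pi_0)^{-1}\psi\rangle=-1$. As before, $H+\Pi_0+2\psi\otimes\psi$ is positive definite with determinant $|D_s|$.

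Each element of the stabiliser of $s$ multiplies $e$ and $\psi$ by a common sign. Suppose that the sign $-1$ occurs. Since $\mathsf G$ is connected, $s^+$ and $s^-$ are then already joined below level $\mathcal F(s)$. Such an edge changes $\mathcal K_N$ only by a factor $1+O(e^{-cN})$. We discard it, and $\hat v$ extends continuously over this orbit.

Otherwise, $\psi$ extends to a smooth equivariant family $(\psi_y)_{y\in\mathcal O}$. Let $y(m)$ be the point of $\mathcal O$ nearest to $m$, and put
$$\eta(m)=(m-y(m))(\psi_{y(m)}),\qquad\tilde Y=\sqrt N\eta(m_N),\qquad\theta_s=\Phi(\tilde Y).$$
The function $\eta$ is smooth and invariant near $\mathcal O$. Since $\Pi_0\psi=0$, we have $D\eta(s)=\psi$.

Let $\mathcal N$ denote the McKean–Vlasov vector field. On $\{|m_N-s|<\delta_1\}$, Taylor's and Itô's formulas give
$$|\tilde Y-Y|\le\frac{C|S|^2}{\sqrt N},\qquad|\nabla\tilde Y-\nabla Y|\le\frac{C|S|}{\sqrt N},\qquad|\mathcal L\tilde Y-\mathcal LY|\le C|S|\,|\mathcal N(\mu_N)|_{\mathbb H}+\frac C{\sqrt N}.$$
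Since $\mathcal N(s)=0$, we have $|\mathcal N(\mu_N)|_{\mathbb H}\le C\|\mu_N-s\|_{H^{2-j}}$. As $j$ is large, all three errors are $O(N^{-1/2})$ in every $L^p(\mathbf P)$. So, as in (10), $\mathcal L\theta_s$ equals $\Phi'(\tilde Y)$ times a term of that order.

Also $e^{-\tilde Y^2}\le e^{-Y^2+C\delta_1|S|^2}$. For small $\delta_1$, Lemma 2 therefore applies to $\rho\omega e^{-\tilde Y^2}$. Using (17), we obtain all three parts of Lemma 6, with $\tilde Y$ in place of both $Y$ and $Y'$.

**5. Gluing and dynamics.** By (11), $F$ is an invariant Morse–Bott function. Its sublevel sets are built by attaching disc bundles over connected orbits [Wa]. Only the minima and the saddles retained in part 4 change the components.

On the normal space at $s$, the function $\eta$ is the linear form $\psi$. The operator $H+2\psi\otimes\psi$ is nonnegative with kernel $\ker H$. For large $\kappa$, the form (11) is therefore positive definite on normal vectors annihilated by $\psi$. So Lemma 7 holds, with the two sides distinguished by the sign of $\eta$.

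The function $\hat v$ is invariant because $\mathsf G$ is connected. We make $U$ invariant by building it from distances to invariant sets. The errors in Proposition 8 are exponentially small, so they absorb the powers of $N$. Proposition 9 and Theorem 1 follow for invariant functions.

In Section 7, all hitting times are invariant. In Step 2 we align $x$ and $y$ by a group element as well as a permutation. In Step 3 we average the laws over $\mathsf G$ before applying the spectral theorem. The rest of the proof is unchanged. ∎

## 9. Proof of the Corollary

Here $\phi(x)=x$ and $A=-\gamma I$. Hence $\Psi(0)=0$ and $D\Psi(m)=\gamma C_m$, so
$$\Psi(m)=\gamma\bar C_mm,\qquad\bar C_m=\int_0^1C_{tm}\,dt .$$
At a fixed point, the Hessian and $I-\gamma C_m$ have the same eigenvalues other than $1$.

Each of $\gamma C_m$ and $\gamma\bar C_m$ has at most one eigenvalue in $[1,\infty)$. This is trivial for (DZ). For (AC), it follows from $\gamma<4$ and the Brascamp–Lieb bound $C_m\le(-\Delta)^{-1}$.

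We use two correlation inequalities for $\varphi^4$ measures [Si]. By the FKG inequality, $C_m$ has a nonnegative kernel. By the GHS inequality, if $m\ge0$ then the kernel of $C_{tm}$ is nonincreasing in $t\ge0$.

Let $m\ne0$ be a fixed point. Then $1$ is the simple top eigenvalue of $\gamma\bar C_m$, with eigenvector $m$. The kernel is nonnegative, so $m$ has constant sign. By symmetry we may take $m\ge0$.

The function $t\mapsto\langle m,C_{tm}m\rangle$ is not constant on $[0,1]$. Otherwise, analyticity would give $\langle m,\Psi(tm)\rangle=t|m|^2$ for all $t$, contradicting Lemma 1. Since this function is nonincreasing,
$$\gamma\langle m,C_mm\rangle<|m|^2<\gamma\langle m,C_0m\rangle .$$
The second inequality gives $\gamma\|C_0\|>1$.

Let $k\ge0$ be a unit top eigenvector of $C_m$. Then $\gamma\|C_m\|\le\gamma\langle k,\bar C_mk\rangle\le1$. Equality would force $k$ to be a multiple of $m$, which the first inequality excludes. So every nonzero fixed point is stable.

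Now suppose that $\gamma\|C_0\|>1$. Then $\nu$ is a nondegenerate saddle, and (ND) holds. By Lemma 7, the stable states form a nonempty connected graph with one edge. They come in pairs $\pm m$, so there are exactly two. Theorems 1 and 2 give the stated formulas.

As $g\to0$, the quantity $\gamma\|C_0\|$ tends to $\gamma>1$ for (AC), and to $\gamma/(\gamma-1)_+\in(1,\infty]$ for (DZ).

Finally, for (DZ), equation (9) says that $\psi$ is a multiple of $(\lambda-L_s)^{-1}x$. This gives the stated equation for $\lambda_s$. The spectral measure of $x$ for $-L_s$ has mass $C_0$ and first moment $1$. It is not a point mass, because $L_sx$ is cubic. Jensen's inequality for the strictly concave function $y\mapsto y/(\lambda_s+y)$ gives $1/\gamma<1/(\lambda_s+1/C_0)$. That is, $\lambda_s<\gamma-1/C_0$. ∎

## References

[Ba] S. Banerjee, *Metastability and sharp propagation-of-chaos thresholds for mean-field interacting diffusions on the circle*, arXiv:2610.08755.

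[BBD] R. Bauerschmidt, T. Bodineau, B. Dagallier, *A criterion on the free energy for log-Sobolev inequalities in mean-field particle systems*, preprint, 2025.

[BBI] A. Bianchi, A. Bovier, D. Ioffe, *Sharp asymptotics for metastability in the random field Curie–Weiss model*, Electron. J. Probab. 14 (2009).

[BD] M. Brooks, G. Di Gesù, *Eyring–Kramers asymptotics for infinite-dimensional stochastic gradient systems*, arXiv:2606.16083.

[BEGK] A. Bovier, M. Eckhoff, V. Gayrard, M. Klein, *Metastability in reversible diffusion processes I*, J. Eur. Math. Soc. 6 (2004).

[BG] N. Berglund, B. Gentz, *Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond*, Electron. J. Probab. 18 (2013).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BM] K. Bashiri, G. Menz, *Metastability in a continuous mean-field model at low temperature and strong interaction*, Stochastic Process. Appl. 134 (2021); arXiv:1910.11828.

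[Bo] E. Bolthausen, *Laplace approximations for sums of independent random vectors*, Probab. Theory Related Fields 72 (1986).

[Ch] S. Chatterjee, *Stein's method for concentration inequalities*, Probab. Theory Related Fields 138 (2007).

[DG] D. Dawson, J. Gärtner, *Large deviations and tunnelling for particle systems with mean field interaction*, C. R. Math. Rep. Acad. Sci. Canada 8 (1986).

[DP] G. Da Prato, *Kolmogorov Equations for Stochastic PDEs*, Birkhäuser, 2004.

[DRW] G. Da Prato, M. Röckner, F.-Y. Wang, *Singular stochastic equations on Hilbert spaces: Harnack inequalities for their transition semigroups*, J. Funct. Anal. 257 (2009).

[DZ] A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.

[FOT] M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*, 2nd ed., de Gruyter, 2011.

[GS] R. Gvalani, A. Schlichting, *Barriers of the McKean–Vlasov energy via a mountain pass theorem in the space of probability measures*, J. Funct. Anal. 279 (2020).

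[LLW] X. Liu, Z. Liu, W. Wang, *Gaussian fluctuations of Lyapunov–Perron reductions for mean field interacting SPDEs*, arXiv preprint, November 2026.

[LM] D. Le Peutrec, L. Michel, *Sharp spectral asymptotics for non-reversible metastable diffusion processes*, Probab. Math. Phys. 1 (2020).

[M1] P. Monmarché, *Long-time propagation of chaos and exit times for metastable mean-field particle systems*, arXiv:2503.00157.

[M2] P. Monmarché, *Equivalence between N-particle log-Sobolev inequalities and non-linear Łojasiewicz inequalities for a class of mean field systems*, arXiv:2609.06574.

[Pa] R. Palais, *Morse theory on Hilbert manifolds*, Topology 2 (1963).

[PS] I. Pinelis, A. Sakhanenko, *Remarks on inequalities for large deviation probabilities*, Theory Probab. Appl. 30 (1986).

[Si] B. Simon, *The $P(\phi)_2$ Euclidean (Quantum) Field Theory*, Princeton University Press, 1974.

[Sz] A.-S. Sznitman, *Topics in propagation of chaos*, Lecture Notes in Math. 1464, Springer, 1991.

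[Wa] A. Wasserman, *Equivariant differential topology*, Topology 8 (1969).
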